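# Weak approximation of Kyle's model of insider trading

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kyle's sequential auction model as the time between auctions goes to zero, allowing non-Gaussian values, several assets and an arbitrary flow of private information. For bounded values, we prove that the prices and the insider's expected profit converge along every sequence of equilibria. The same holds for square integrable values under a growth condition on the pricing rules. The limit is given by a martingale control problem. When the insider knows the value from the start, it is the price of Back's equilibrium, and we obtain a rate. We also prove that the discrete equilibria exist, with public randomization, when orders are bounded, and for unrestricted orders on one asset whose bounded value is known to the insider.

## 1. Introduction

The sequential auction model of Kyle [17] is the standard description of how private information enters prices. An insider knows the value $V$ of an asset and trades at dates $t_1<\dots<t_n=T$. Her order $x_k$ is added to an independent noise order $\xi_k\sim N(0,t_k-t_{k-1})$. A market maker sees only $y_k=x_k+\xi_k$ and sets the price
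$$p_k=\mathbb E[V\mid y_1,\dots,y_k].$$
The insider takes the pricing rule as given and maximizes $\mathbb E\sum_k(V-p_k)x_k$. For Gaussian $V$, Kyle constructed a linear equilibrium and proved that it converges to an equilibrium in continuous time. He left open whether nonlinear equilibria exist; see McLennan, Monteiro and Tourky [20] for the case of one auction.

Much of the later theory works directly in continuous time. Back [2] constructed an equilibrium for a general law of $V$. Back and Pedersen [5] and Campi, Çetin and Danilova [8] treated certain flows of private information. Back, Cocquemas, Ekren and Lioui [4] treated several assets by optimal transport.

Whether these models describe the limit of Kyle's auctions has, to our knowledge, remained open outside the linear Gaussian case. The discrete equilibria have no closed form, and they are not known to be unique or Markovian. The convergence results that we know concern particular equilibria: linear Gaussian ones in Caldentey and Stacchetti [7], and equilibria of a different, Poisson, market in Back and Baruch [3] and Çetin and Xing [9]. Existence is also delicate. Kühn and Lorenz [16] prove it for several auctions when the distributions and the order sets are finite, and pass to a continuum of orders for one auction.

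Our main result is that, for bounded $V$, all sequences of equilibria have the same limiting price process and the same limiting profit. No linearity, monotonicity or Markov property is assumed. For unbounded $V$ we need a growth condition on the pricing rules. In particular, nonlinear equilibria of the Gaussian model which satisfy it have the same limit as Kyle's.

The method comes from the weak approximation of second-order BSDEs by Possamaï and Tan [21], which extends Dolinsky, Nutz and Soner [12]. They compare discrete time martingales with a supremum over continuous martingales. One inequality comes from discretizing a control. The other comes from a weak formulation, which is reduced to the strong one by randomization. An equilibrium is not an optimizer, but we show that its profit satisfies two such inequalities. Tightness of measure-valued controls, also used in [21], gives our existence theorem.

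Several other ideas are borrowed. The insider's profit equals the noise traders' loss [17], and she can trade inconspicuously (Back [2], Cho [10]). Rochet and Vila [22] used a variational principle for one auction in which the insider sees the noise. De Meyer [11] and Gensbittel [13] found our static limit as a martingale of maximal variation in zero-sum games. Our limit problem is a causal transport problem in the sense of [18, 1]. Public randomization was used to restore existence in dynamic games by Harris, Reny and Robson [15].

Section 2 presents the limit problem, the auction model and the results. Section 3 computes the limit in two examples. Convergence is proved in Section 4 and existence in Section 5. The Appendix contains two lemmas on Gaussian noise.

We write $x\cdot y$ for the scalar product, $\|\cdot\|_q$ for the $L^q$ norm, $y_{\le k}=(y_1,\dots,y_k)$, and $\mathbb F^X$ for the filtration generated by $X$. We often realize a conditional law on a Polish space as a Borel function of the conditioning variable and an independent uniform variable. This function can be chosen Borel in the joint law as well.

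## 2. The Kyle model and its weak approximation

Let $E$ be a Polish space with a Borel probability $\nu$, and let $V\in L^2(\nu;\mathbb R^d)$ be the vector of asset values. The insider's information on the state $\omega\in E$ is an increasing family $(\mathcal S_t)_{0\le t\le T}$ of countably generated sub-$\sigma$-fields of the Borel $\sigma$-field. Put
$$\overline V:=\mathbb E\Big[V\,\Big|\,\bigvee_{t<T}\mathcal S_t\Big].$$
The information is *static* if $\omega=V$ and $\mathcal S_t=\sigma(V)$ for all $t$.

### 2.1. A martingale control problem

**Definition 2.1.** A *system* is a probability space carrying a variable $\omega$ of law $\nu$, a filtration $\mathbb G$ and a $d$-dimensional $\mathbb G$-Brownian motion $B$, such that $\mathcal G_t$ and $\omega$ are conditionally independent given $\mathcal S_t$ for each $t$. Equivalently,
$$\mathbb E\big[\zeta\,\big(g(\omega)-\mathbb E[g(\omega)\mid\mathcal S_t]\big)\big]=0\tag{2.1}$$
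for all bounded $\mathcal G_t$-measurable $\zeta$ and all bounded Borel $g$. The *price* of the system is the martingale $\mathbb E[V\mid\mathcal G_t]$.

Condition (2.1) says that the market cannot learn anything before the insider does. We maximize the covariation of the price with $B$:
$$\Pi^*:=\sup_{\text{systems}}\mathbb E[V\cdot B_T].\tag{2.2}$$
The next result shows that the optimal price is unique and is a functional of $B$ alone.

**Theorem 2.2.** *The supremum in (2.2) is attained. There is a continuous square integrable martingale $H$ on Wiener space such that, for every system and every $s<T$,*
$$\mathbb E\big|\mathbb E[V\mid\mathcal G_s]-H_s(B)\big|\le C_d\,\|V\|_2^{1/2}\,(T-s)^{-1/4}\big(\Pi^*-\mathbb E[V\cdot B_T]\big)^{1/2},\tag{2.3}$$
*where $C_d$ depends only on $d$. Moreover, $H_T(B)=\overline V$ in every optimal system.*

### 2.2. Sequential auctions

Fix a grid $\Delta=\{0=t_0<\dots<t_n=T\}$, with $h_k=t_k-t_{k-1}$ and $|\Delta|=\max_kh_k$. Fix also a bound $K\in(0,\infty]$ on the trading rate. Kyle's model has $K=\infty$.

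The following variables are independent: the state $\omega$, a private uniform variable $U$, public uniform variables $\gamma_1,\dots,\gamma_n$, and noise orders $\xi_k\sim N(0,h_kI_d)$. A *strategy* $\chi$ defines orders by
$$x_k=\chi_k(\omega,U,\gamma_{\le k},y_{<k}),\qquad y_k=x_k+\xi_k,$$
where $\chi_k$ is $\mathcal S_{t_{k-1}}\otimes$Borel measurable and $|\chi_k|\le Kh_k$. The public information is $\mathcal F_k=\sigma(\gamma_{\le k},y_{\le k})$. A *pricing rule* is a family of Borel maps $p_k(\gamma_{\le k},y_{\le k})\in\mathbb R^d$. Strategies and pricing rules are free to ignore $\gamma$.

The mean price of an order $x$, and the gain at auction $k$, are
$$\bar p_k(x)=\int p_k(\gamma_{\le k},y_{<k},x+z)\,N(0,h_kI_d)(dz),\qquad g_k=(V-\bar p_k(x_k))\cdot x_k .$$
A strategy is *admissible* against $p$ if the integrals $\bar p_k(x_k)$ converge absolutely a.s. and each $g_k$ is integrable. Its profit is then
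$$\Pi(\chi,p)=\sum_k\mathbb E[g_k].$$
This equals $\sum_k\mathbb E[(V-p_k)\cdot x_k]$ whenever those terms are integrable.

**Definition 2.3.** Let $\varepsilon\ge0$. A pair $(\chi,p)$ is an *$\varepsilon$-equilibrium* if:

(i) under $\chi$, we have $p_k=\mathbb E[V\mid\mathcal F_k]$ for all $k$;

(ii) $\chi$ is admissible against $p$, and $\Pi(\chi,p)\ge\Pi(\chi',p)-\varepsilon$ for every $\chi'$ admissible against $p$.

An *equilibrium* is a $0$-equilibrium.

Let $\mathbb P^0$ be the law of $(\omega,U,\gamma,y)$ when the insider does not trade. Under any strategy, the law of these variables up to auction $k$ has the following density with respect to $\mathbb P^0$:
$$\ell_k(x,y)=\exp\sum_{j\le k}\frac{|y_j|^2-|y_j-x_j|^2}{2h_j}.\tag{2.4}$$
All these laws are equivalent, so (i) determines the pricing rule almost everywhere. If $|x_j|\le\kappa h_j$ for all $j$, successive conditioning gives
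$$\mathbb E^0[\ell_k^r]\le e^{r(r-1)\kappa^2T/2},\qquad r\notin(0,1).\tag{2.5}$$

**Theorem 2.4.** *An equilibrium exists on every grid in each of the following cases:*

(i) *$K<\infty$;*

(ii) *$K=\infty$, $d=1$, $V$ is bounded and the information is static.*

### 2.3. Weak approximation

For each $n$, let $(\chi^n,p^n)$ be an $\varepsilon_n$-equilibrium for a grid $\Delta_n$ with $n$ auctions and a bound $K_n\in(0,\infty]$. We suppose that
$$|\Delta_n|\to0,\qquad K_n\to\infty,\qquad\varepsilon_n\to0 .$$
Put $\Pi_n=\Pi(\chi^n,p^n)$ and $p_0^n=\mathbb E[V]$. Let $P^n_t=p^n_k$, where $k$ is the last index with $t_k\le t$.

**Assumption 2.5.** For some $q>1$, we have $|\Delta_n|^{1/2}\max_k\|p_k^n\|_{L^q(\mathbb P^0)}\to0$.

**Remark 2.6.** The assumption is automatic when $V$ is bounded, since then $|p^n_k|\le\|V\|_\infty$ almost everywhere. It is also automatic when $K_n^2=o(\log(1/|\Delta_n|))$, since Hölder's inequality and (2.5) give
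$$\mathbb E^0|p^n_k|^{3/2}\le\mathbb E^0[\ell_k^{-3}]^{1/4}\,\|V\|_2^{3/2}\le e^{3K_n^2T/2}\,\|V\|_2^{3/2}.$$
Finally, it holds for pricing rules that grow polynomially in $\max_j|y_1+\dots+y_j|$, uniformly in $n$.

Our main result is the following.

**Theorem 2.7.** (i) *We have $\Pi_n\le\Pi^*$ for every $n$.*

(ii) *Under Assumption 2.5, and in particular for bounded $V$, we have $\Pi_n\to\Pi^*$. Moreover, there are Brownian motions $B^n$, defined on extensions of the probability spaces, such that*
$$\mathbb E\Big[\sup_{t\le T}|P^n_t-H_t(B^n)|^2\Big]\to0\qquad\text{and}\qquad\mathbb E|P^n_T-\overline V|^2\to0 .$$

**Remark 2.8.** The theorem concerns prices and profits. We do not prove that the insider's holdings converge. This would require some nondegeneracy, since every strategy is optimal when $V$ is constant. We do not know whether Assumption 2.5 can be dropped for unbounded $V$, or whether Theorem 2.4 holds without public randomization. Uniqueness for a fixed number of auctions is not addressed.

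## 3. Examples

### 3.1. Static information

By Brenier's theorem [6], there is a convex function $\Gamma$ such that $\nabla\Gamma$ sends $N(0,TI_d)$ to $\nu$, and $V=\nabla\Gamma(B_T)$ maximizes $\mathbb E[V\cdot B_T]$ among all couplings of these two laws. With static information, (2.1) always holds. Hence
$$\Pi^*=\mathbb E[\nabla\Gamma(B_T)\cdot B_T],\qquad H_t(B)=H(t,B_t),\qquad H(t,z):=\mathbb E[\nabla\Gamma(z+B_T-B_t)].$$
This is the pricing rule of Back [2] for $d=1$, and that of [4] for $d>1$.

Let $\widehat Z_k=\sum_{j\le k}\mathbb E[\xi_j\mid\mathcal F_j]$. This is the cumulative order flow, net of the market maker's estimates of the insider's orders.

**Corollary 3.1.** *Suppose that the information is static.*

(i) *If Assumption 2.5 holds and $\nu$ is not carried by an affine hyperplane, then $\mathbb E\max_k|B^n_{t_k}-\widehat Z^n_k|^2\to0$.*

(ii) *If $|V|\le M$ and $K=\infty$, every $\varepsilon$-equilibrium on a grid of mesh $h$ satisfies*
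$$0\le\Pi^*-\Pi(\chi,p)\le\varepsilon+\frac{\Pi^*h}{2T}+M\sqrt{2dh}\,\log\Big(1+\frac Th\Big).$$

By (2.3) and Proposition 4.2 below, part (ii) also gives a rate for prices. For exact equilibria, at dates bounded away from $T$, the $L^1$ error is $O(h^{1/4}|\log h|^{1/2})$.

*Proof.* (i) Let $0<s<T$ and $e=z-z'\ne0$. By convexity, $(H(s,z)-H(s,z'))\cdot e$ is the expectation of a nonnegative variable. If it vanishes, then $\Gamma$ is affine on every line parallel to $e$, necessarily with a common slope. Then $e\cdot V$ is constant, which is excluded. So $H(s,\cdot)$ is injective, and $B_s$ is a Borel function of $H(s,B_s)$.

Given $\delta>0$, we can therefore find $s<T$ and a bounded continuous $f$ with $\|B_T-f(H(s,B_s))\|_2<\delta$. By Proposition 4.2, $\widehat Z^n_n=\mathbb E[B^n_T\mid\mathcal F_n]$. Theorem 2.7 now gives
$$\limsup_n\|B_T^n-\widehat Z_n^n\|_2\le\limsup_n\|B_T^n-f(P^n_s)\|_2\le\delta .$$
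We conclude by Doob's inequality for the martingale $B^n_{t_k}-\widehat Z^n_k$.

(ii) Using $U$, the insider draws $G\sim N(0,I_d)$ with $V=\nabla\Gamma(\sqrt T\,G)$. She plays the strategy of Lemma A.2 on the whole grid, with $\eta=h$. It is admissible, since prices are bounded and orders are Gaussian. That lemma gives
$$\mathbb E\Big[V\cdot\sum_kx_k\Big]\ge\Pi^*\sqrt{\frac T{T+h}}\ge\Pi^*\Big(1-\frac h{2T}\Big)$$
and, since $r_{k-1}\le2r_k$,
$$\sum_k|\mathbb E[p_k\cdot x_k]|\le M\sum_k\frac{h_k}{r_{k-1}}\mathbb E|y_k|\le M\sqrt{2dh}\,\log\frac{r_0}{r_n}.$$
The result follows from Definition 2.3(ii) and Theorem 2.7(i). ∎

### 3.2. A Gaussian flow of information

Let $d=1$, let $\omega=\beta$ be a Brownian path, and let $\Sigma$ be continuous and nondecreasing, with $\Sigma(0)>0$. Take $\mathcal S_t=\sigma(\beta_u:u\le\Sigma(t))$ and $V=\beta_{\Sigma(T)}$. Let $c$ be the largest convex function on $[0,T]$ with $c(0)=0$ and $c\le\Sigma$, and put $\lambda=\sqrt{c'}$. We claim that
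$$\Pi^*=\int_0^T\lambda_t\,dt,\qquad H_t(B)=\int_0^t\lambda_s\,dB_s .$$

The system with $B_t=\int_0^t\lambda_s^{-1}d\beta_{c(s)}$ and $\mathbb G=\mathbb F^B$ has this value and this price. For any other system, write $\mathbb E[V\mid\mathcal F^B_t]=\int_0^t\theta\,dB$. By (2.1), $w(t):=\mathbb E\int_0^t\theta_s^2ds\le\Sigma(t)$.

The function $\lambda$ is positive and nondecreasing, it increases only on $\{c=\Sigma\}$, and $c(T)=\Sigma(T)$. So $1/\lambda_t=m((t,T])$ for a positive measure $m$ carried by $\{c=\Sigma\}$. Therefore
$$2\,\mathbb E[VB_T]=2\,\mathbb E\int_0^T\theta\,dt\le\int_0^T\lambda\,dt+\int w\,dm\le\int_0^T\lambda\,dt+\int c\,dm=2\int_0^T\lambda\,dt,$$
which proves the claim.

When $\Sigma(t)\ge t\Sigma(T)/T$ for all $t$, the price impact $\lambda$ is constant, as in [5]. Otherwise it increases over time.

## 4. Proof of the convergence result

### 4.1. Proof of Theorem 2.2

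We first show that a system can be improved whenever its price is not a functional of $B$.

**Lemma 4.1.** *Let $c_d=\sqrt d+2$. If a system satisfies $\mathbb E[V\cdot B_T]\ge\Pi^*-\varepsilon$, then for $s<T$,*
$$\Big(\mathbb E\big|\mathbb E[V\mid\mathcal G_s]-\mathbb E[V\mid\mathcal F^B_s]\big|\Big)^2\le\frac{16c_d\|V\|_2\,\varepsilon}{\sqrt{T-s}}.$$

*Proof.* Put $\tau=T-s$, $D=\mathbb E[V\mid\mathcal G_s]-\mathbb E[V\mid\mathcal F^B_s]$ and $\delta=\mathbb E|D|\le\|V\|_2$. We may assume that $\delta>0$. Let $e=D/|D|$, with $0/0=0$, and $\zeta=\frac12(e-\mathbb E[e\mid\mathcal F^B_s])$. Then $\zeta$ is $\mathcal G_s$-measurable, and
$$|\zeta|\le1,\qquad\mathbb E[\zeta\mid\mathcal F_s^B]=0,\qquad\mathbb E[V\cdot\zeta]=\mathbb E[D\cdot\zeta]=\delta/2 .$$
For $u\in(0,1]$, set
$$\alpha=u\zeta/\sqrt\tau,\qquad Y_t=B_t+(t-s)^+\alpha,\qquad\widehat\alpha_t=\mathbb E[\alpha\mid\mathcal F^Y_t].$$
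By the innovation theorem [19, Chapter 7], $B'_t=Y_t-\int_s^{t\vee s}\widehat\alpha_r\,dr$ is an $\mathbb F^Y$-Brownian motion. Since $\mathcal F^Y_t\subset\mathcal G_t$, the pair $(\mathbb F^Y,B')$ defines a system.

For $t>s$, the bridge of $Y$ on $[s,t]$ equals that of $B$. It is independent of $\mathcal G_s\vee\sigma(B_t-B_s)$. Hence $\widehat\alpha_t=\mathbb E[\alpha\mid\mathcal F^B_s,\,Y_t-Y_s]$, and Lemma A.1 gives
$$\|\widehat\alpha_t\|_2\le\frac{u^2}\tau\big(\sqrt{d\tau}+u\sqrt\tau\big)+\frac{u^3}{2\sqrt\tau}\le\frac{c_du^2}{\sqrt\tau}.$$
It follows that
$$\Pi^*\ge\mathbb E[V\cdot B'_T]\ge\Pi^*-\varepsilon+\sqrt\tau\Big(\frac{u\delta}2-c_d\|V\|_2u^2\Big).$$
Take $u=\delta/(4c_d\|V\|_2)$. ∎

*Proof of Theorem 2.2.* (i) Replacing $\mathbb G$ by $\mathbb F^B$ does not change the value of a system. So we maximize over the couplings of $\nu$ and Wiener measure that satisfy (2.1) for $\zeta=f(B_{\cdot\wedge t})$, with $f$ bounded and continuous. This set is tight.

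Since the law of $\omega$ is fixed, $\mathbb E[g(\omega)f(B)]$ is weakly continuous on the set of couplings for every $g\in L^1(\nu)$. To see this, approximate $g$ in $L^1(\nu)$ by bounded continuous functions. The constraint (2.1) is therefore closed. The objective is continuous, by truncation of $B_T$ in $L^2$. Thus an optimal system with $\mathbb G=\mathbb F^B$ exists. Its price is a martingale of a Brownian filtration, so it has a continuous version $H(B)$.

(ii) Take any system, with value $\Pi^*-\varepsilon$ and price $P$. Form a new system by tossing a fair coin, revealed at time $0$, to choose between this system and the optimal one. Condition (2.1) is preserved, and the value is $\Pi^*-\varepsilon/2$.

Let $M_s(B)$ be the conditional expectation of $V$ given $\mathcal F_s^B$ in the mixture. Lemma 4.1 gives
$$\tfrac12\mathbb E|P_s-M_s(B)|+\tfrac12\mathbb E|H_s(B)-M_s(B)|\le(8c_d\|V\|_2\,\varepsilon)^{1/2}(T-s)^{-1/4}.$$
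The first expectation is taken in the given system, and the second involves only Wiener measure. The triangle inequality yields (2.3).

(iii) Take an optimal system. By (2.3), applied with $\mathbb F^B$, we have $\mathbb E[V\mid\mathcal F^B_t]=H_t(B)$ for $t<T$, and hence also for $t=T$.

Fix $s<T$. Let $B'$ equal $B$ on $[0,s]$ and continue with the increments of an independent Brownian motion. Set $\mathcal G'_t=\mathcal F^{B'}_t$ for $t<s$, and $\mathcal G'_t=\mathcal F^{B'}_t\vee\mathcal S_s$ for $t\ge s$. This is a system. Its price at time $s$ is $\mathbb E[V\mid\mathcal S_s]$, and its value is
$$\mathbb E[V\cdot B_s]=\Pi^*-\mathbb E[(H_T-H_s)\cdot(B_T-B_s)]\ge\Pi^*-\sqrt{d(T-s)}\,\|H_T-H_s\|_2 .$$
By Lemma 4.1,
$$\big(\mathbb E\big|\mathbb E[V\mid\mathcal S_s]-H_s\big|\big)^2\le16c_d\sqrt d\,\|V\|_2\,\|H_T-H_s\|_2 .$$
Letting $s\uparrow T$, we get $H_T(B)=\overline V$. ∎

### 4.2. Proof of the convergence theorem

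The upper bound comes from turning a discrete market into a system. The Brownian motion is built from noise orders resampled from the market maker's posterior.

**Proposition 4.2.** *Let $\chi$ be admissible against $p$, and let Definition 2.3(i) hold. Then*
$$\mathbb E[g_k]=\mathbb E[p_k\cdot\xi_k].\tag{4.1}$$
*Moreover, an extension of the probability space carries a system such that*
$$\mathbb E[V\mid\mathcal G_{t_k}]=p_k,\qquad\mathbb E[V\cdot B_T]=\Pi(\chi,p).$$
*Given $\mathcal F_n$, the increments of $B_{t_k}-\widehat Z_k$ are independent and centered.*

*Proof.* Let $\psi$ be Lipschitz and compactly supported, and equal to $1$ near $0$. The maps $f_R(x)=x\psi(x/R)$ are bounded, and Lipschitz uniformly in $R$. Since $\mathbb E[(V-p_k)\cdot f_R(y_k)]=0$,
$$\mathbb E[g_k\psi(x_k/R)]=\mathbb E\big[(V-p_k)\cdot(f_R(x_k)-f_R(y_k))\big].$$
Let $R\to\infty$. Dominated convergence gives $\mathbb E[g_k]=-\mathbb E[(V-p_k)\cdot\xi_k]$, which is (4.1).

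Add independent uniform variables $U'_k$ and independent Brownian bridges $b_k$ on $[t_{k-1},t_k]$. Choose $\xi'_k$, a function of $(\gamma_{\le k},y_{\le k},U'_k)$, with the same conditional law as $\xi_k$ given $\mathcal F_k$. Set $B_0=0$ and
$$B_t=B_{t_{k-1}}+\frac{t-t_{k-1}}{h_k}\,\xi'_k+b_k(t),\qquad t_{k-1}\le t\le t_k .$$
Let $\mathcal G_{t_k}=\mathcal F_k\vee\sigma(U'_j,b_j:j\le k)$, and $\mathcal G_t=\mathcal G_{t_{k-1}}\vee\mathcal F^B_t$ for $t_{k-1}<t<t_k$.

Like $\xi_k$, the variable $\xi'_k$ has law $N(0,h_kI_d)$ and is independent of $\mathcal F_{k-1}$. The earlier auxiliary variables are independent of $\mathcal F_k\vee\sigma(U_k',b_k)$. So $(\xi'_k,b_k)$ is independent of $\mathcal G_{t_{k-1}}$, and $B$ is a $\mathbb G$-Brownian motion.

The $\sigma$-field $\mathcal G_{t_k}$ is contained in the one generated by $\mathcal S_{t_{k-1}}$ and a family of variables independent of $\omega$. This gives (2.1).

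Clearly $\mathbb E[V\mid\mathcal G_{t_k}]=p_k$, and therefore
$$\mathbb E[V\cdot\xi'_k]=\mathbb E[p_k\cdot\xi'_k]=\mathbb E[p_k\cdot\xi_k].$$
Summing and using (4.1) gives the value. Finally, given $\mathcal F_n$, the $\xi_k'$ are independent with means $\mathbb E[\xi_k\mid\mathcal F_k]$. ∎

For the lower bound, we discretize an optimal system by orders that the market maker cannot predict.

**Lemma 4.3.** *For every $\varepsilon>0$ there is $\kappa<\infty$ such that every sufficiently fine grid has a strategy, not using $\gamma$, with*
$$|x_k|\le\kappa h_k,\qquad\mathbb E[x_k\mid y_{<k}]=0,\qquad\mathbb E\Big[V\cdot\sum_kx_k\Big]\ge\Pi^*-\varepsilon .$$

*Proof.* (i) Take an optimal system and an integer $m\ge2$. Put $s_j=jT/m$ and
$$G_j=\sqrt{m/T}\,(B_{s_j}-B_{s_{j-1}}),\qquad1\le j<m .$$
By (2.1), the law of $G_j$ given $(\omega,G_{<j})$ depends on $\omega$ only through $\mathcal S_{s_j}$. Using $U$, the insider can therefore generate variables with the same joint law with $\omega$, in such a way that she knows $G_j$ at time $s_j$.

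She does not trade while $t_{k-1}<s_1$. In the auctions with $s_j\le t_{k-1}<s_{j+1}$, she applies Lemma A.2 to $G_j$, with a fixed $\eta>0$. The $G_j$ are independent standard Gaussian vectors, so the blocks are independent and $\mathbb E[x_k\mid y_{<k}]=0$. By Lemma A.2, as $|\Delta|\to0$,
$$\mathbb E\Big[V\cdot\sum_kx_k\Big]\longrightarrow\Big(1+\frac{\eta m}T\Big)^{-1/2}\mathbb E[V\cdot B_{T-T/m}].$$
Choose $m$, and then $\eta$, so that this limit exceeds $\Pi^*-\varepsilon/2$. Put $\alpha_k=x_k/h_k$ and $\alpha^*=\max_k|\alpha_k|$. By Doob's inequality, $\alpha^*$ is bounded in $L^4$ uniformly in the grid.

(ii) We now truncate and recenter. With $\alpha_k$ the same random variables, define
$$\alpha'_k=\alpha_k\mathbf 1_{|\alpha_k|\le R},\qquad y_k'=h_k\alpha'_k+\xi_k,\qquad f_k(y'_{<k})=\mathbb E[\alpha'_k\mid y'_{<k}],$$
where we take $|f_k|\le R$. Let $x''_k=h_k(\alpha'_k-f_k(y'_{<k}))$. This is a strategy, because the insider can recover the past noise from the past order flow.

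Its order flow is $y''_k=y'_k-h_kf_k(y'_{<k})$, which generates the same filtration as $y'$. Hence $|x''_k|\le2Rh_k$ and $\mathbb E[x''_k\mid y''_{<k}]=0$.

On $\{\alpha^*\le R\}$ we have $(\alpha',y')=(\alpha,y)$. Also $\mathbb E[\alpha_k\cdot f_k(y_{<k})]=0$. Therefore
$$\mathbb E|f_k(y'_{<k})|^2=\mathbb E\big[\alpha'_k\cdot f_k(y'_{<k})-\alpha_k\cdot f_k(y_{<k})\big]\le2\,\mathbb E\big[(\alpha^*)^2\mathbf 1_{\alpha^*>R}\big].$$
So $\|\sum_k(x''_k-x_k)\|_2\le3T\|\alpha^*\mathbf 1_{\alpha^*>R}\|_2$. This tends to $0$ as $R\to\infty$, uniformly in the grid. Take $R$ large and $\kappa=2R$. ∎

*Proof of Theorem 2.7.* Part (i) follows from Proposition 4.2. We prove part (ii) in two steps.

*Step 1: profits.* For large $n$ we have $K_n\ge\kappa$, so the insider may play the strategy of Lemma 4.3 against $p^n$. We compute under this strategy, with constants independent of $n$ and $k$.

By Lemma A.1,
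$$\|\mathbb E[x_k\mid\mathcal F_k]\|_r\le C_rh_k^{3/2}\qquad\text{for all }r<\infty .$$
By (2.5) and Hölder's inequality, $\|p_k^n\|_{(1+q)/2}\le C\|p_k^n\|_{L^q(\mathbb P^0)}$. The strategy is thus admissible, and
$$\sum_k|\mathbb E[p^n_k\cdot x_k]|=\sum_k\big|\mathbb E\big[p^n_k\cdot\mathbb E[x_k\mid\mathcal F_k]\big]\big|\le C|\Delta_n|^{1/2}\max_k\|p_k^n\|_{L^q(\mathbb P^0)}\longrightarrow0 .$$
Definition 2.3(ii) gives $\liminf_n\Pi_n\ge\Pi^*-\varepsilon$. Since $\varepsilon$ is arbitrary, $\Pi_n\to\Pi^*$.

*Step 2: prices.* Let $(\mathbb G^n,B^n)$ be the system of Proposition 4.2 for $(\chi^n,p^n)$, and put $M^n_s=\mathbb E[V\mid\mathcal G^n_s]$. By (2.3) and Step 1, $M^n_s-H_s(B^n)\to0$ in $L^1$ for each $s<T$. The squares are uniformly integrable, so the convergence holds in $L^2$.

The $\sigma$-field $\mathcal F_n$ is conditionally independent of $\omega$ given $\mathcal S_{t_{n-1}}$. Hence $p_n^n=\mathbb E[\overline V\mid\mathcal F_n]$, and $\|p^n_n\|_2\le\|\overline V\|_2=\|H_T\|_2$. It follows that
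$$\|p^n_n-M^n_s\|_2^2=\|p_n^n\|_2^2-\|M^n_s\|_2^2\le\|H_T-H_s\|_2^2+o(1).$$
Thus $\limsup_n\|p^n_n-H_T(B^n)\|_2\le2\|H_T-H_s\|_2$, and the right side tends to $0$ as $s\uparrow T$.

The process $p^n_k-H_{t_k}(B^n)$ is a $(\mathcal G^n_{t_k})$-martingale. Doob's inequality and the continuity of $H$ give the uniform convergence. Finally,
$$\|\overline V-p_n^n\|_2^2=\|H_T\|_2^2-\|p^n_n\|_2^2\to0.\qquad∎$$

## 5. Proof of the existence result

The grid is fixed in this section, and constants may depend on it.

### 5.1. Bounded orders

Let $K<\infty$. Let $\mathcal K$ be the set of laws $\rho$ of $(\omega,x_1,\dots,x_n)$ such that $\omega\sim\nu$ and, for each $k$, $|x_k|\le Kh_k$ and $x_{\le k}$ is conditionally independent of $\omega$ given $\mathcal S_{t_{k-1}}$. As in Section 4.1, $\mathcal K$ is convex and weakly compact. Write $\rho_k$ for the marginal law of $(\omega,x_{\le k})$.

The *plan* of a strategy is the law $\rho(\gamma,y)$ of $(\omega,\chi_1,\dots,\chi_n)$ with $(\gamma,y)$ frozen. It takes values in $\mathcal K$, and $\rho_k$ depends only on $(\gamma_{\le k},y_{<k})$. Conversely, every Borel map with these two properties is a plan: draw $x_k$ from its conditional law under $\rho_k$, given $\mathcal S_{t_{k-1}}$ and $x_{<k}$.

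By (2.4) and Bayes' formula, Definition 2.3(i) holds for
$$p_k=\Phi_k(\rho,y):=\frac{\int V\ell_k(x,y)\,d\rho}{\int\ell_k(x,y)\,d\rho}.\tag{5.1}$$
Against this rule, a strategy with plan $\rho'$ earns $\mathbb E^0[F(\rho',\rho,y)]$, where
$$F(\rho',\rho,y)=\sum_k\int\ell_k(x,y)\,(V-\Phi_k(\rho,y))\cdot x_k\,d\rho' .$$
The functions $\Phi_k$ and $F$ are continuous and bounded by $Ce^{C|y|}$, and $F$ is affine in $\rho'$. In particular, every strategy is admissible.

*Proof of Theorem 2.4(i).* *Step 1.* Let $q_m:\mathbb R^d\to\mathbb R^d$ be finitely valued Borel maps converging pointwise to the identity. Let $\mathcal A_m$ be the set of plans for which $\rho_k$ depends only on $(q_m(y_j))_{j<k}$. It is a nonempty compact convex subset of a finite power of $\mathcal K$.

The correspondence
$$\rho\longmapsto\operatorname*{argmax}_{\rho'\in\mathcal A_m}\mathbb E^0[F(\rho',\rho,y)]$$
has a closed graph and nonempty convex values. On a compact convex subset of a locally convex space, such a correspondence has a fixed point (Glicksberg [14]). Call it $\rho^m$.

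*Step 2.* Along a subsequence, the law of $(\rho^m,y)$ under $\mathbb P^0$ converges to that of some $(\rho,y)$. In the limit, $y_k$ still has law $N(0,h_kI_d)$ and is independent of $(\rho_k,y_{<k})$. We can therefore realize the limit under $\mathbb P^0$, by sampling $\rho_k$ as a function of $(\rho_{k-1},y_{<k},\gamma_k)$. This defines a plan. Let $\chi$ be a strategy with this plan, and let $p$ be given by (5.1). By uniform integrability,
$$\mathbb E^0[F(\rho^m,\rho^m,y)]\to\Pi(\chi,p).$$

*Step 3.* Let $\chi'$ be any strategy. Under $\mathbb P^0$ and given $(\rho,y)$, the $\gamma_k$ are independent, and the law of $\gamma_k$ depends only on $(\rho_k,y_{<k})$. The insider can simulate them privately without changing her profit. So we may assume that $\chi'_k$ is a function of $(\omega,U,\rho_k,y_{<k})$.

By approximation in $\mathbb P^0$-probability and dominated convergence, it is enough to treat maps $\chi'_k$ that are continuous in $(\rho_k,y_{<k})$. The plan of $\chi'$ is then a continuous function $\Psi(\rho,y)$.

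The plan $\Psi(\rho^m,q_m(y))$ belongs to $\mathcal A_m$, where $q_m$ acts on each $y_j$. Hence
$$\mathbb E^0\big[F(\Psi(\rho^m,q_m(y)),\rho^m,y)\big]\le\mathbb E^0[F(\rho^m,\rho^m,y)].$$
Letting $m\to\infty$ gives $\Pi(\chi',p)\le\Pi(\chi,p)$. ∎

### 5.2. Unbounded orders

Now let $d=1$ and let the information be static. Let $[a,b]$ be the convex hull of the support of $V$. We assume $a<b$, the other case being trivial.

For each integer $K\ge\max_k1/h_k$, take an equilibrium from Section 5.1. Its prices (5.1) lie in $[a,b]$. We write $\mathbb P$ and $\mathbb E$ for the equilibrium law and expectation. Constants and tightness statements are uniform in $K$.

**Lemma 5.1.** *We have $\mathbb E|g_k|\le C$, and the orders $x_k$ are tight under both $\mathbb P$ and $\mathbb P^0$.*

*Proof.* Let $\mathcal I_k=\sigma(V,U,\gamma_{\le k},y_{<k})$, and put
$$J_k=\mathbb E\Big[\sum_{j\ge k}g_j\,\Big|\,\mathcal I_k\Big],\qquad J_{n+1}=0,\qquad\varphi_k(v)=\sup_{|x|\le Kh_k}(v-\bar p_k(x))\,x .$$
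On any event of $\mathcal I_k$, the insider may place one order $x$ and then stop trading. Since $\bar p_k$ is continuous, optimality gives
$$J_k\ge\varphi_k(V)\ge0\quad\text{a.s.}\tag{5.2}$$
By (4.1), $\mathbb E[J_k]\le C$. Since $g_k=J_k-\mathbb E[J_{k+1}\mid\mathcal I_k]$, the first claim follows.

Suppose by induction that $x_{<k}$ is tight under both laws. Then so is $\log\ell_{k-1}$, the log-density of $\mathbb P$ on $\mathcal I_k$. Tightness of $\mathcal I_k$-measurable variables therefore has the same meaning under $\mathbb P$ and $\mathbb P^0$. We prove that $x_k$ is tight in three steps.

(i) *The variables $x_k^+\mathbf 1_{V<b}$ and $x_k^-\mathbf 1_{V>a}$ are tight.*

Fix $v\in(a,b)$. If $\varphi_k(v)>M$, convexity gives $\varphi_k>M$ on $[a,v]$ or on $[v,b]$. Under $\mathbb P^0$, $V$ is independent of the function $\varphi_k$. Hence
$$\mathbb P^0(\varphi_k(V)>M)\ge\min\big(\nu[a,v],\nu[v,b]\big)\,\mathbb P^0(\varphi_k(v)>M).$$
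By (5.2), $\varphi_k(v)$ is tight. Now use $(v-V)x_k\le\varphi_k(v)+|g_k|$, with $v$ close to $b$ or to $a$.

(ii) *For each $c>0$, the variable $x_k\mathbf 1_{\varphi_k(V)\ge c}$ is tight.*

Write $o(1)$ for a quantity that tends to $0$ as $M\to\infty$, uniformly in $K$. By (i), for $j\ge k$,
$$\mathbb E[(b-p_j)\mathbf 1_{y_k>M}]=\mathbb E[(b-V)\mathbf 1_{y_k>M}]=o(1).\tag{5.3}$$
For $j>k$, writing $x_j=y_j-\xi_j$ gives $\mathbb E[g_j\mathbf 1_{y_k>M}]=\mathbb E[(p_j-b)\xi_j\mathbf 1_{y_k>M}]$. By (5.3) and the Cauchy–Schwarz inequality,
$$\mathbb E[J_{k+1}\mathbf 1_{y_k>M}]=o(1).\tag{5.4}$$

Let $A=\{\chi_k>2M\}\in\mathcal I_k$. Consider the deviation that replaces the $k$th order by $M$ on $A$ and keeps all the other maps $\chi_j$. Denote its expectation by $\mathbb E'$. The continuation value is the same function $J_{k+1}$ of $(V,U,\gamma_{\le k+1},y_{\le k})$, so optimality gives
$$\mathbb E'[J_{k+1}\mathbf 1_A]\le\mathbb E[J_k\mathbf 1_A]+(b-a)M\le C(1+M).$$
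For $x>2M$ and $y\le M$, the $N(x,h_k)$ density at $y$ is at most $e^{-M^2/(2h_k)}$ times the $N(M,h_k)$ density. Thus
$$\mathbb E[J_{k+1}\mathbf 1_A\mathbf 1_{y_k\le M}]\le C(1+M)e^{-M^2/(2h_k)}.$$
Together with (5.4), this gives $\mathbb E[J_{k+1}\mathbf 1_A]=o(1)$.

Let $\psi$ be $0$ below $2M$, $1$ above $3M$, and affine in between. The map $f(x)=x\psi(x)$ is $4$-Lipschitz. As in the proof of (4.1),
$$|\mathbb E[\psi(x_k)g_k]|=\big|\mathbb E[(V-p_k)(f(x_k)-f(y_k))]\big|\le4\,\mathbb E\big[|V-p_k|\,|\xi_k|\,(\mathbf 1_{y_k>M}+\mathbf 1_{|\xi_k|>M})\big].$$
This is $o(1)$ by (5.3), since $|V-p_k|\le(b-V)+(b-p_k)$. We conclude that $\mathbb E[\psi(x_k)J_k]=o(1)$. By (5.2), $\mathbb P(x_k>3M,\ \varphi_k(V)\ge c)=o(1)$. Negative orders are treated symmetrically.

(iii) *The variables $1/\varphi_k(b)$ and $1/\varphi_k(a)$ are tight.*

Put $D=b-\bar p_k(1)\le\varphi_k(b)$. The Cauchy–Schwarz inequality gives $b-\bar p_k(-1)\le C\sqrt D$. So there is $c>0$ such that $D<c$ implies $\varphi_k(a)\ge\bar p_k(-1)-a\ge c$. By (i) and (ii), $x_k$ is tight on the event $\{D<c,\ V<b\}$.

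By (2.4) and (5.1), we have $D\ge\mathbb E^0[Z\mid\gamma_{\le k},y_{<k}]$, where
$$Z=(b-V)\exp\Big(-\sum_{j<k}\frac{(y_j-x_j)^2}{2h_j}\Big)\int e^{-(y-x_k)^2/(2h_k)}\,N(1,h_k)(dy).$$
The variable $1/Z$ is tight on $\{D<c,\ V<b\}$. Since $D$ and $V$ are independent under $\mathbb P^0$, for $\eta<c$ we get
$$\nu[a,b)\;\mathbb P^0(D<\eta)\le\mathbb P^0(D<c,\ V<b,\ Z\le\sqrt\eta)+\eta^{-1/2}\,\mathbb E^0[Z\mathbf 1_{D<\eta}].$$
The last term is at most $\sqrt\eta$. So the right side tends to $0$ with $\eta$, uniformly in $K$. This proves the claim for $b$, and the case of $a$ is symmetric.

Step (i) controls $x_k$ on $\{a<V<b\}$, and steps (ii) and (iii) control it on $\{V\in\{a,b\}\}$. This completes the induction. ∎

*Proof of Theorem 2.4(ii).* Regard the plans $\rho^K$ as random laws on $[a,b]\times\mathbb R^n$. By Lemma 5.1, they are tight under $\mathbb P^0$. Along a subsequence, $(\rho^K,y)$ converges in law to some $(\rho,y)$. By (2.4), the functions $\Phi_k$ remain continuous, with values in $[a,b]$. Construct $(\chi,p)$ as in Step 2 of Section 5.1. Then Definition 2.3(i) holds.

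Under $\mathbb P^0$, the conditional law of $(V,x)$ given $(\rho^K,y)$ is $\rho^K$. So the laws of $(V,x,\rho^K,y)$ under $\mathbb P^0$ converge. The equilibrium laws are obtained from them by the continuous density $\ell_n(x,y)$. The limit law weighted by $\ell_n$ is the law under $\chi$, and so has mass one. Hence the equilibrium laws converge weakly to the law under $\chi$.

The variables $g_k$ and $p_k\xi_k$ are continuous functions of $(V,x,\rho,y)$. By Lemma 5.1 and Fatou's lemma, $\chi$ is admissible. By (4.1) and the uniform integrability of $p_k\xi_k$, the equilibrium profits converge to $\Pi(\chi,p)$.

A bounded deviation $\chi'_k(V,U,\rho_k,y_{<k})$, continuous in $(\rho_k,y_{<k})$, is available for all large $K$, and its profit converges. As in Step 3 of Section 5.1, we obtain $\Pi(\chi',p)\le\Pi(\chi,p)$ for every bounded strategy $\chi'$.

Finally, let $\chi'$ be any admissible strategy. Stop it for good just before its first order of size larger than $M$. The stopped strategy is bounded, and its gains are $g'_k\mathbf 1_{\max_{j\le k}|x'_j|\le M}$. Dominated convergence, as $M\to\infty$, extends the inequality to $\chi'$. ∎

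## Appendix

The first lemma says that one noisy observation reveals little about a bounded trading rate.

**Lemma A.1.** *Let $\mathcal A$ be a $\sigma$-field and $\alpha$ a random vector with $|\alpha|\le\kappa$ and $\mathbb E[\alpha\mid\mathcal A]=0$. Let $\xi\sim N(0,hI_d)$ be independent of $\mathcal A\vee\sigma(\alpha)$, and put $y=h\alpha+\xi$. Then*
$$|\mathbb E[\alpha\mid\mathcal A,y]|\le\kappa^2|y|+\kappa^3h/2 .$$

*Proof.* Fix $y$ and let $f(\alpha)=\alpha\cdot y-h|\alpha|^2/2$. Tilt the conditional law of $\alpha$ given $\mathcal A$ by $e^{uf}$, and let $m(u)$ be the mean of the tilted law. Then $m(0)=0$, and $m(1)=\mathbb E[\alpha\mid\mathcal A,y]$ by Bayes' formula. The derivative $m'(u)$ is the covariance of $\alpha$ and $f$ under the tilted law. Its norm is at most $\kappa(\kappa|y|+h\kappa^2/2)$. ∎

The second lemma is the Gaussian filtering computation for linear strategies of the kind used by Kyle [17].

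**Lemma A.2.** *Let $i<i'$, $\delta=t_{i'}-t_i$, $\eta>0$ and $r_k=t_{i'}-t_k+\eta$. Let $G\sim N(0,I_d)$ be independent of $\xi$. For $i<k\le i'$, set*
$$x_k=h_k\sqrt{\frac{r_i}{r_{k-1}r_k}}\,\big(G-\mathbb E[G\mid y_{i+1},\dots,y_{k-1}]\big),\qquad y_k=x_k+\xi_k .$$
*Then the $y_k$ are independent, with laws $N(0,h_kr_{k-1}r_k^{-1}I_d)$, and*
$$\mathbb E[x_k\mid y_{i+1},\dots,y_k]=\frac{h_k}{r_{k-1}}\,y_k .$$
*Moreover, $\sum_kx_k$ equals $cG$ plus a linear function of $\xi$, where*
$$\frac\delta{\sqrt{\delta+\eta}}\le c\le\frac\delta{\sqrt{\delta+\eta}}\sqrt{1+\frac{|\Delta|}\eta}.$$

*Proof.* All the variables are linear in $(G,\xi)$ and the coordinates are independent, so we may take $d=1$. We show by induction that the conditional variance of $G$ after auction $k$ is $r_k/r_i$. This is true for $k=i$.

If it holds at $k-1$, then $x_k$ is independent of the earlier $y_j$ and has variance $h_k^2/r_k$. This gives the law of $y_k$ and the regression of $x_k$ on $y_k$. Observing $y_k$ raises the conditional precision of $G$ by
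$$\frac{h_kr_i}{r_{k-1}r_k}=\frac{r_i}{r_k}-\frac{r_i}{r_{k-1}},$$
which completes the induction. Finally,
$$c=\sum_k\mathbb E[x_kG]=\frac1{\sqrt{r_i}}\sum_kh_k\sqrt{\frac{r_{k-1}}{r_k}},$$
and $1\le r_{k-1}/r_k\le1+|\Delta|/\eta$. ∎
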